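\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\vol{\qopname\relax o{vol}}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Rectangular diagrams of random knots: volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the order of growth of the hyperbolic volume of a random knot in the Petaluma model and in the grid model. With probability tending to one, a random knot of size $n$ has volume between $cn\log n$ and $3\pi n\log n$, where $c>0$ is an absolute constant. This order was predicted by experiments, and the lower bound was open. The proof uses a coarse version of rectangular diagrams of surfaces. We find about $n\log n$ loops in the knot complement such that any surface can be deformed to cross them a number of times proportional to its Euler characteristic. In a manifold of small volume, nearly geodesic surfaces would cross these loops too often.
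\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A rectangular diagram of a knot with $n$ vertical edges is encoded by two permutations. Choosing them at random gives the grid model of random knots. The Petaluma model~\cite{EHLN1}, which comes from the petal projections of~\cite{Ad}, is obtained by freezing one of the permutations. In both models a typical edge is about as long as the whole knot. So, in contrast to random walks and random planar diagrams, there is no evident source of small connected summands.

Every fixed knot type is known to have probability tending to zero in these models~\cite{EHLN2,Wi}. The geometry of the knots has been studied mostly by experiment, and they are expected to be hyperbolic~\cite{EZ,Do}. Computations of C.\,Even-Zohar~\cite{EZ} suggest that the volume of a random knot with $n$ petals grows like $n\log n$. C.\,Adams and G.\,Kehne~\cite{AK} proved an upper bound asymptotic to $4\pi n\log n$. The problem of a matching lower bound is raised in~\cite{EZ}.

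More is known for other models. The expected volume of a random alternating diagram is linear in its size~\cite{Ob}. Random braids and bridge presentations with a fixed number of strands give hyperbolic links~\cite{Ma,IM}, and the volume of a random Heegaard splitting of fixed genus obeys a law of large numbers~\cite{Vi}. These results use either alternation or the mapping class group of a fixed surface, and neither is available for us.

We prove here that in both models the volume has order $n\log n$ with probability tending to one. Hyperbolicity is established on the way, since the argument needs it. We also lower the constant in the upper bound to $3\pi$, for all rectangular diagrams. It follows that the largest volume of a knot with arc index, or petal number, at most $n$ has order $n\log n$.

Our starting point is the idea of I.\,Dynnikov and M.\,Prasolov~\cite{DP} to present a surface in $\mathbb S^3=\mathbb S^1*\mathbb S^1$ by rectangles in the torus. In the proof of their Proposition~5 the arcs in which a surface meets the pages of an open book are collected into parallel families. Each family becomes a tile lying over a rectangle whose interior contains no vertex of the knot diagram. We use a coarse form of this construction, which applies to singular surfaces, and call the families bands. A random diagram leaves little room for empty rectangles, and we deduce that the number of bands is bounded by a multiple of the Euler characteristic. Euler characteristic counts for surfaces in open books go back to Bennequin and Birman--Menasco, and were applied to rectangular diagrams in~\cite{Cr,Dy}.

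Rectangles of area $1/n$ come in about $\log n$ essentially different shapes. For each shape we place about $n$ small graphs in the knot complement, so that a band meets a bounded number of all these graphs on average. This is then applied to the nearly geodesic surfaces of J.\,Kahn and V.\,Markovi\'c~\cite{KM}. The idea of studying these surfaces by the Gauss--Bonnet formula in a second geometry comes from~\cite{CMN,LN}, where that geometry is Riemannian.

\begin{rema}
The constants below are not optimized, and the lower bound says nothing about the sizes accessible to experiment.
\end{rema}

Section~\ref{good} introduces knots in good position and counts bands. In Section~\ref{probes} the count is converted into a lower bound for the volume. The knot is deterministic in these two sections. The main result, Theorem~\ref{main}, is stated and proved in Section~\ref{random}.

\section{Knots in good position}\label{good}
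\subsection{Definitions}
Let $\mathbb S^1=\mathbb R/\mathbb Z$ be the boundary of a round disc $D$. We write $\mathbb S^3=W_+\cup W_-$, where $W_+=\mathbb S^1\times D$ and $W_-=D\times\mathbb S^1$ are glued along the torus $\mathbb T$ with coordinates $(\theta,\varphi)$. The discs $\{\theta\}\times D$ and $D\times\{\varphi\}$ are \emph{the upper} and \emph{the lower pages}.

\begin{defi}
\emph{A rectangular diagram of size $n$} is given by distinct points $\theta_i\in\mathbb S^1$ and distinct points $\varphi_i\in\mathbb S^1$, $i\in\mathbb Z/n$. Its $i$th \emph{column} is the chord of an upper page joining $(\theta_i,\varphi_i)$ to $(\theta_i,\varphi_{i+1})$. Its $i$th \emph{row} is the chord of a lower page joining $(\theta_{i-1},\varphi_i)$ to $(\theta_i,\varphi_i)$. Rows and columns are called \emph{edges}, and their union is the knot of the diagram.
\end{defi}

We will have to move some edges, so let $K$ be any knot transverse to $\mathbb T$. The points of $K\cap\mathbb T$ are \emph{punctures}, and the components of $K\cap W_\pm$ are \emph{upper} and \emph{lower arcs}. Put $M=\mathbb S^3\setminus K$, $H_\pm=W_\pm\setminus K$, and $\Lambda=10^7$.

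\begin{defi}
\emph{A gauge} consists of new coordinates $x=x(\theta)$, $y=y(\varphi)$ with values in $\mathbb R/\mathbb Z$ and two continuous functions $p,q:\mathbb T\to(0,1/(100\Lambda)]$ with constant product, subject to the following condition. Let $B(z,r)$ be the rectangle centered at $z$ of width $2rp(z)$ and height $2rq(z)$. Then $1/2\leqslant p(z')/p(z)\leqslant2$ for all $z'\in B(z,\Lambda)$.

The rectangles $B(z,\Lambda)$ are called \emph{boxes}. An arc of $K$ is \emph{long} if no box contains both its ends.
\end{defi}

In this section distances are measured in the coordinates $x,y$.

\begin{defi}
The knot $K$ is in \emph{good position} with respect to a gauge if:
\begin{enumerate}
\item[(G1)] the exteriors of $K$ in $W_+$ and $W_-$ are handlebodies;
\item[(G2)] there is an upper page disjoint from $K$ over every $x$-interval of length $\min p$, and such a lower page over every $y$-interval of length $\min q$;
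\item[(G3)] for any $z$, every rectangle of width $p(z)$ and height $q(z)$, wherever it is placed, contains an end of an upper arc that lies in a page and has its ends at least $1/3$ apart, and also an end of a lower arc with these properties;
\item[(G4)] if both ends of an arc $\alpha\subset W_\pm$ lie in a box $B$, then there is a long arc $\alpha'\subset W_\pm$ with no end in $B$ such that the loop formed by $\alpha$ and a path in $B$ is not contractible in $W_\pm\setminus\alpha'$;
\item[(G5)] there is an arc with ends $z,z'$ such that no other arc in the same solid torus joins $B(z,\Lambda)$ to $B(z',\Lambda)$.
\end{enumerate}
\end{defi}

Until the end of Section~\ref{probes} the knot $K$ is in good position.

\begin{lemm}\label{box}
If a rectangle $B$ lies in a box, then $\pi_1(B\setminus K)\to\pi_1(H_\pm)$ is injective.
\end{lemm}

\begin{proof}
Otherwise the loop theorem gives a disc in $H_\pm$ whose boundary encloses some punctures in $B$. It cuts a ball off $W_\pm$. An arc $\alpha$ in this ball has both ends in $B$, and the arc $\alpha'$ from (G4) lies outside the ball. But $\alpha$ closes up to a loop in the ball, which contradicts (G4).
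\end{proof}

\begin{lemm}\label{net}
There is a graph $\mathscr E\subset\mathbb T$ whose vertices are the punctures and whose faces are discs, such that a face whose closure contains a point $z$ lies in $B(z,40)$.
\end{lemm}

\begin{proof}
Measure lengths by $|dx|/p+|dy|/q$, and take a very fine rectangular grid having the punctures among its vertices. By (G3) each vertex is joined to a puncture by a grid path of length at most $4$. Choose a spanning forest of shortest paths to the set of punctures. Its trees have diameter at most $8$. Contract each tree to its puncture by a map supported in a small neighborhood of the tree, and let $\mathscr E$ be the image of the grid. Its faces have diameter less than $20$, which implies the claim.
\end{proof}

\subsection{Reduced maps}
Let $F$ be a compact connected oriented surface. A map $f:F\to M$ is \emph{allowable} if $f(\partial F)$ misses $\mathbb T$ and there is a finite set of pages disjoint from $K\cup f(\partial F)$ that includes an upper page over every $x$-interval of length $4\min p$ and a lower page over every $y$-interval of length $4\min q$. By (G2) this always holds if $F$ is closed. All maps are taken in general position, and homotopies are fixed on $\partial F$.

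The curves $\Gamma=f^{-1}(\mathbb T)$ cut $F$ into \emph{pieces}, the components of $F_\pm=f^{-1}(W_\pm)$. \emph{The complexity} of $f$ is the lexicographically ordered pair formed by the number of points in $f^{-1}(\mathscr E)$ and the number of components of $\Gamma$.

\begin{defi}
\emph{A fold} is a rectangle $R\subset F_\pm$ with two opposite sides in $\Gamma$, each crossing the same edge $e$ of $\mathscr E$ once, such that $f|_R$ is homotopic in $H_\pm$, relative to these sides, to a map into a thin neighborhood of $e$ in $\mathbb T\setminus K$ that sends the other two sides off $\mathscr E$. The map $f$ is \emph{reduced} if it has no folds and no piece is a disc bounded by a component of $\Gamma$ that is contractible in $\mathbb T\setminus K$.
\end{defi}

\begin{lemm}\label{reduce}
{\rm(i)} A map of least complexity in its homotopy class is reduced.

{\rm(ii)} An embedded incompressible torus of least complexity in its isotopy class is reduced.
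\end{lemm}

\begin{proof}
(i) Pushing a fold through $\mathbb T$ removes two points of $f^{-1}(\mathscr E)$. A disc of the forbidden kind can be pushed through $\mathbb T$ because $\pi_2(H_\pm)=0$, and this removes a component of $\Gamma$.

(ii) The usual innermost disc argument shows that the pieces are incompressible and that there are no forbidden discs. Suppose there is a fold. Then, in the universal cover of $H_\pm$, a lift of a piece meets a lift of an edge twice. Lifts of pieces are disjoint and separating, so we may choose the two points with no other intersection between them. We get a subarc $\alpha$ of an edge of $\mathscr E$, lying in the boundary of a component $X$ of $H_\pm$ cut along $F$, which is homotopic in $X$ to a path in a piece $P\subset\partial X$.

Apply the loop theorem to this loop in the surface formed by $P$ and a neighborhood of $\alpha$. The boundary of the resulting embedded disc is made of parts of the given loop, each used at most once. Since $P$ is incompressible, it runs along $\alpha$ exactly once. An isotopy across this disc reduces the complexity.
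\end{proof}

\subsection{Bands}
Put $L=5000$. Start at a point of a component of $\Gamma$, with image $z$, and follow the component until its image first reaches $\partial B(z,L)$. The arc traversed is \emph{a full segment}. Repeat from its end until the starting point is reached, the last arc being possibly incomplete. The ends of full segments are \emph{marks}. The parts into which the marks cut $\Gamma$, including closed components without marks, are \emph{segments}. Thus each segment is mapped into a rectangle $B(z,L)$.

Let $\sigma$ be the number of full segments, so there are at most $2\sigma$ marks. Let $\nu_\pm$ be the sum of $\max(0,-\chi(P))$ over the pieces $P\subset F_\pm$, and $\nu=\nu_++\nu_-$.

Take a finite set of upper pages missing $f(\partial F)$. The arc components of their preimage are \emph{page arcs}. A page arc is \emph{inessential} if it cuts a disc without marks off its piece. Two essential page arcs are \emph{parallel} if they cut off a rectangle without marks. \emph{A band} is a class of parallel arcs together with the rectangles between them. A band in a piece that is an annulus without marks is called \emph{closed}. The other bands are \emph{open}.

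\begin{lemm}\label{count}
There are at most $4\sigma+3\nu_+$ open bands in $F_+$.
\end{lemm}

\begin{proof}
Let a piece $P$ have $m$ marks and $k>0$ open bands. Cut it along one arc from each band. To a resulting region $R$ with $a$ arc sides and $b$ marks assign the number $j(R)=(a+b)/2-\chi(R)$. These numbers add up to $m/2-\chi(P)$. Either $R$ is a disc with $a=b=1$ and $j(R)=0$, or $a\leqslant6j(R)$. Hence $2k\leqslant m+6(m/2-\chi(P))$, that is, $k\leqslant2m-3\chi(P)$. It remains to sum over the pieces.
\end{proof}

The next statement replaces the fact that a tile lies over an empty rectangle.

\begin{lemm}\label{narrow}
Let $f$ be reduced. Let $R\subset F_+$ be a rectangle bounded by two page arcs $a_1,a_2$, whose pages miss $K$, and two subarcs $\gamma,\gamma'$ of segments, with $f(\gamma)\subset B(z,L)$. Then the two pages are less than $100p(z)$ apart.
\end{lemm}

\begin{proof}
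Suppose not. Write $p=p(z)$, $q=q(z)$, and let $f(\gamma')\subset B(z',L)$. Then $2Lp(z')\geqslant100p$, so $q(z')\leqslant100q$. Let $Y,Y'$ be the $y$-projections of $B(z,L)$ and $B(z',L)$.

Assume that $Y$ and $Y'$ are at least $q$ apart. Place a $p\times q$ rectangle between the two pages, in the middle of the shorter gap between $Y$ and $Y'$. The upper arc $\alpha$ given by (G3) ends in the other gap, so it separates $Y$ from $Y'$ in its page. The half of this page adjacent to $Y$ is crossed by $f(\gamma)$ an odd number of times and misses the rest of $f(\partial R)$. This is impossible, since $f(R)$ misses $\alpha$.

So $Y$ and $Y'$ are less than $q$ apart, and the ends of $f(\gamma')$ lie in $B(z,\Lambda)$. Hence $p(z')/p\in[1/4,4]$, and both $f(\gamma)$ and $f(\gamma')$ lie in $B=B(z,10L)$. Each $f(a_i)$ is homotopic in its page to a vertical segment $b_i\subset B$. By Lemma~\ref{box} the loop formed by $f(\gamma),b_2,f(\gamma'),b_1$ lifts to a loop in the universal cover of $\mathbb T\setminus K$.

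The graph dual to the lift of $\mathscr E$ is a tree. The faces meeting the lifts of $b_1$ and of $b_2$ form two subtrees. They are disjoint, since a face meeting $b_1$ stays within $80p$ of its page. So the lifts of $\gamma$ and $\gamma'$ cross a common edge, both in the direction from $b_1$ to $b_2$. A neighborhood of an arc in $R$ joining the two crossing points is a fold, a contradiction.
\end{proof}

\begin{prop}\label{euler}
If $f$ is allowable and reduced, and $\Gamma\ne\varnothing$, then $4\sigma\leqslant\nu\leqslant-2\chi(F)$.
\end{prop}

\begin{proof}
We use the pages from the definition of an allowable map. Let $\sigma_+$ full segments end on a vertical side of their rectangle $B(z,L)$. For each of them choose $40$ upper pages between its ends, pairwise at least $100p(z)$ apart. The segment crosses each page an odd number of times, so each page gives a page arc with exactly one end on the segment. These arcs are essential, and by Lemma~\ref{narrow} they belong to $40$ different open bands. A band is attached to at most two segments, so $40\sigma_+\leqslant2(4\sigma+3\nu_+)$.

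The other full segments are treated in the same way in $F_-$. Adding up, we get $40\sigma\leqslant16\sigma+6\nu$, that is, $4\sigma\leqslant\nu$.

By Lemma~\ref{box} the boundary of any disc piece contains a full segment. So there are at most $2\sigma\leqslant\nu/2$ such pieces, and $\chi(F)\leqslant\nu/2-\nu$.
\end{proof}

\subsection{There are no essential tori}

\begin{prop}\label{tori}
Every embedded incompressible torus in $M$ is peripheral.
\end{prop}

\begin{proof}
Let the torus $F$ have least complexity. By (G1) we have $\Gamma\ne\varnothing$, so $\sigma=\nu=0$ by Proposition~\ref{euler}. Thus all pieces are annuli, and each component of $\Gamma$ is essential in $F$ and bounds a disc in some $B(z,L)$. This disc contains punctures. Let $P\subset W_\pm$ be a piece, and $E,E'$ the discs bounded by $\partial P$. As $P$ is incompressible, each component of $H_\pm$ cut along $P$ has free fundamental group.

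Suppose $E\subset E'$. The torus $P\cup\overline{E'\setminus E}$ bounds a region $X\subset W_\pm$. A regular neighborhood of $X\cup E$ in $\mathbb S^3$ is a ball, so $X$ is a knot exterior with meridian $\partial E$. An arc of $K$ in $X$ would have both ends in $E'$, and would close up to a loop contractible in $X\cup E$, contrary to (G4). So $X$ misses $K$ and has free fundamental group. Hence it is the exterior of an unknot, and $P$ is parallel to $\overline{E'\setminus E}$. Pushing $X$ through $\mathbb T$ reduces the complexity, which is impossible.

So $E$ and $E'$ are disjoint, and $P\cup E\cup E'$ bounds a ball $U\subset W_\pm$. If an arc had both ends in $E$, the arc $\alpha'$ from (G4) would have to lie in $U$, with both ends in $E'$. It would then not be long. By symmetry, all arcs in $U$ join $E$ to $E'$.

It follows that the discs bounded by the components of $\Gamma$ all contain the same number of punctures. The set of punctures in these discs is closed under passing to the other end of an arc, so it includes every puncture. By (G5) each disc contains just one. Then $U\cap K$ is a single arc, which is unknotted in $U$ since $\pi_1(U\setminus K)$ is free. Shrinking the curves of $\Gamma$ to small meridians, and then the pieces to thin tubes, gives a homotopy of $F$ into the boundary of a tubular neighborhood of $K$. So $F$ is peripheral.
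\end{proof}

\section{Probes and hyperbolic volume}\label{probes}
\subsection{Definition}
From now on lengths are measured in $\theta,\varphi$ unless we say otherwise. Let $n$ be larger than a suitable absolute constant, and assume in addition that
\begin{enumerate}
\item[(G6)] the $\varphi$-projection of every box is shorter than $n^{-2/5}$, and every $\theta$-interval of length $n^{-4/5}$ has $x$-length less than $\min p$.
\end{enumerate}
We view $D$ as the Klein model of the hyperbolic plane, so chords are geodesics.

\emph{A scale} is a number $s=100^{-j}\in[n^{-1/10},n^{-1/20}]$ with $j\in\mathbb Z$. For each scale divide the $\theta$-circle into $\lfloor ns\rfloor$ equal intervals. \emph{A site} of scale $s$ is a pair $(I,\varphi_*)$, where $I$ is one of these intervals and $\varphi_*\in100s\mathbb Z/\mathbb Z$. We divide $I$ into nine equal consecutive parts $I_1,\ldots,I_9$. The function
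$$w=\frac{\tan\pi(\varphi-\varphi_*)}{\pi s}$$
on $\partial D$ extends to an isometry of $D$ onto the upper half-plane, also denoted by $w$.

\begin{defi}
A site is \emph{a probe} if:
\begin{enumerate}
\item[(P1)] the upper arcs meeting $I\times D$ are chords of distinct pages, which we call columns;
\item[(P2)] there are at most $9/s$ columns over $I$, and exactly six of them have an end with $|w|\leqslant10$. These columns $c_1,\ldots,c_6$ lie over $I_1,I_2,I_4,I_6,I_8,I_9$. At one of their ends $w$ is within $1/10$ of $-3,3,-1,1,-4,4$, respectively. At the other end of $c_i$, the difference $\varphi-\varphi_*$ lies in $[1/5,2/5]$ for odd $i$ and in $[-2/5,-1/5]$ for even $i$.
\end{enumerate}
\end{defi}

Let $O_\pm\subset D$ be the discs $|w-(\pm2+5\mathrm i)|\leqslant1/10$, and $\Omega$ their convex hull. On $\Omega$ we have $|\operatorname{Re}w|\leqslant2.1$, $\operatorname{Im}w\geqslant4.9$, and $|w|\leqslant5.5$. \emph{A ladder} of the probe is a graph
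$$\bigl([\tau_1,\tau_3]\times\{z_-,z_+\}\bigr)\cup\bigl(\{\tau_1,\tau_2,\tau_3\}\times[z_-,z_+]\bigr)\subset H_+,$$
where $z_\pm\in O_\pm$, $\tau_1\in I_3$, $\tau_2\in I_5$, $\tau_3\in I_7$. It has two \emph{rails} and three \emph{rungs}. Its homotopy class does not depend on the five parameters.

\begin{lemm}\label{free}
The fundamental group of a ladder injects into $\pi_1(M)$, and its image is generated by two meridians.
\end{lemm}

\begin{proof}
The two rectangles spanned by the ladder meet $K$ once each, in $c_3$ and $c_4$. These columns are separated by the page $\theta=\tau_2$, so the two meridians generate a free group of rank two in $\pi_1(W_+\setminus(c_3\cup c_4))$, hence in $\pi_1(H_+)$. Suppose a loop in the ladder bounds a singular disc in $M$. The disc is allowable by (G2) and (G6), and we can make it reduced. As its Euler characteristic is positive, Proposition~\ref{euler} gives $\Gamma=\varnothing$. So the loop is contractible in $H_+$.
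\end{proof}

\begin{lemm}\label{hull}
Let $Y,Y'\subset\partial D$ be intervals shorter than $n^{-2/5}$, and $Z$ the convex hull of $Y\cup Y'$. For any probe the following hold.
\begin{enumerate}
\item[(a)] If $Y$ meets $Y'$, or $Y\cup Y'$ misses $\{|w|\leqslant9\}$, then $Z$ misses $\Omega$.
\item[(b)] If both $Y$ and $Y'$ contain an end of the same column over $I$, then $Z$ misses $O_\pm$.
\item[(c)] If $Z$ meets $\Omega$, then one of $c_1,c_2$ meets every chord from $Y$ to $Y'$ in projection to $D$. The same is true for $c_5,c_6$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $n^{-2/5}=o(s)$ and $s=o(1)$. In case (a), the set $Z$ lies either in a tiny half-disc centered on the real axis or in $\{|w|\geqslant9\}$. If (b) does not follow from (a), then the column is some $c_i$, and $Y,Y'$ contain its different ends. In this case $Z\cap\{|w|\leqslant6\}$ lies within $1/10+o(1)$ of one of the lines $\operatorname{Re}w=\pm1,\pm3,\pm4$.

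For (c), the crossing chords $c_1,c_2$ divide $\partial D$ into four arcs, and each of $Y,Y'$ contains at most one of the four ends. Suppose that each of $c_1,c_2$ misses some chord from $Y$ to $Y'$. Then $Y$ and $Y'$ meet a common side of $c_1$ and a common side of $c_2$, hence they meet the same one of the four arcs. So $Z$ lies in one of the sets $\{|w|\leqslant4.2\}$, $\{\operatorname{Re}w\geqslant2.8\}$, $\{\operatorname{Re}w\leqslant-2.8\}$, $\{|w|\geqslant9\}$, all of which miss $\Omega$. This also applies to $c_5,c_6$.
\end{proof}

\subsection{Surfaces seldom meet the ladders}

\begin{prop}\label{cross}
There is an absolute constant $C$ with the following property. Let $f:F\to M$ be allowable, with $\chi(F)\leqslant0$ and $f(\partial F)\subset H_-$. Then one can choose a ladder for each probe, and a map homotopic to $f$, having at most $C|\chi(F)|$ intersections with all these ladders together.
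\end{prop}

\begin{proof}
\emph{Step 1. Tighten the segments.}
Make $f$ reduced. Then $\sigma+\nu\leqslant3|\chi(F)|$, by Proposition~\ref{euler} if $\Gamma\ne\varnothing$ and trivially otherwise. The pieces and the marks are fixed from now on.

Take the pages of all columns lying over the intervals of the probes. They cut $W_+$ into \emph{slabs}. A slab is \emph{empty} if its interior misses $K$. By (P1) the ladders pass only through empty slabs. Deform each segment in its set $B(z,L)\setminus K$, keeping the marks fixed, so that it crosses our pages as few times as possible.

Now there are no inessential page arcs. Indeed, let an outermost one cut off a subarc $\gamma$ of a segment, and let $c$ be the column in its page. The ends of $f(\gamma)$ are on the same side of $c$, so the vertical segment $b\subset B(z,L)$ joining them contains both ends of $c$ or neither. The first option contradicts (G4). So $f(\gamma)$ is homotopic to $b$ in $H_+$, hence in $B(z,L)\setminus K$ by Lemma~\ref{box}, and two crossings can be removed.

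Cut $F_+$ along the preimage of the pages, and call the boundary curves of the parts \emph{circuits}. \emph{The corners} of a circuit are the marks and the ends of page arcs on it. Two consecutive arcs of a band belong to a circuit with four corners. We call it \emph{a passage} if the arcs lie in different pages, and \emph{a turn} otherwise. By Lemma~\ref{count} all the remaining circuits together have $O(\sigma+\nu)$ corners.

For a band, let $Y,Y'$ be the $\varphi$-projections of the rectangles $B(z,L)$ of the segments to which it is attached, and $Z$ the convex hull of $Y\cup Y'$. If the band has a turn in an empty slab, then both $Y$ and $Y'$ contain an end of the column in the page of the turn. Otherwise two crossings could be removed from a segment.

\smallskip\noindent\emph{Step 2. Redefine $f$ in the empty slabs.}
Straighten every page arc to a chord, and contract every closed curve in a page to a point. This is possible since a column cuts its page into convex parts. An empty slab with its two columns removed is contractible. So, without changing the homotopy class, we may fill each circuit in it by any disc and send the rest of the surface in the slab to a graph.

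Call a part of a filling \emph{shallow} if its projection to $D$ lies in the convex hull of the $\varphi$-projection of one box. Shallow parts miss all ladders by Lemma~\ref{hull}(a). We choose the fillings as follows, up to shallow parts.
\begin{enumerate}
\item A passage is filled by chords from $Y$ to $Y'$, one in each page, obtained by moving first one end and then the other monotonically.
\item A turn is filled over $Z$, very close to its page.
\item For any other circuit with $k>0$ corners, translate its chords in the $\theta$-direction to the middle page of the slab. They sweep out at most $k$ \emph{strips}. The corners project to the vertices of an ideal polygon in that page, which we fill by at most $k$ ideal triangles.
\end{enumerate}
A circuit without corners is a point or has a shallow filling.

Choose the parameters of all ladders independently and uniformly at random. The graphs mentioned above miss the ladders almost surely. Turns miss the rails by Lemma~\ref{hull}(b). Once the ladders are chosen, we can make the turns thin enough to miss the rungs. It remains to estimate the expected number of intersections with passages, strips, and triangles.

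\smallskip\noindent\emph{Step 3. Count intersections with a band.}
Let $J$ be the $\theta$-projection of the union of the slabs in which the band has passages. It is connected. The passages can meet the ladder of a probe only if $Z$ meets $\Omega$ and $J$ meets $I_3\cup\ldots\cup I_7$. We then say that the band \emph{touches} the probe.

In this case, by Lemma~\ref{hull}(c), the band has no arc in the page of one of $c_1,c_2$, and none in the page of one of $c_5,c_6$. So it stays between these two pages, and $J\subset I$. By Step~1 and Lemma~\ref{hull}(a), it can turn only in the page of a column $c_i$ that joins $Y$ to $Y'$, and there is at most one such column. Hence the band is open and has at most two passages in each slab. By Lemma~\ref{hull}(a) it touches at most two probes of each scale.

A rung lies over $J$ with probability at most $9|J|/|I|$, and then meets the passages at most twice. The lengths $|I|$ for different scales change geometrically, and only those with $|I|\geqslant|J|$ occur. So the expected number of intersections with all rungs is $O(1)$.

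A passage meets a rail at most twice, and only if the point $z_\pm$ lies in $Z$. Seen from $O_\pm$, the intervals $Y,Y'$ subtend angles $O(n^{-2/5}/s)$, so this event has probability $O(n^{-2/5}/s)$. There are at most $18/s$ passages. Thus the expected number of intersections with all rails is $O(n^{-1/5}\log n)$.

So an open band contributes $O(1)$, and a closed band contributes nothing.

\smallskip\noindent\emph{Step 4. Count the other intersections.}
A strip almost surely misses the rails. If it can meet a rung of a probe, then its $\theta$-projection lies in $I$, and the estimate for rungs from Step~3 applies. A triangle almost surely misses the rungs. The discs $O_\pm$ of all probes whose intervals contain a given $\theta$ are pairwise disjoint, and the points $z_\pm$ have uniformly bounded densities with respect to the hyperbolic area. An ideal triangle has area at most $\pi$, so it meets $O(1)$ rails on average.

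The expected total is therefore $O(\sigma+\nu)$, and some choice of the ladders does not exceed it.
\end{proof}

\subsection{The volume is bounded below by the number of probes}

\begin{theo}\label{lower}
There is an absolute constant $c>0$ with the following property. If $K$ is in good position, satisfies {\rm(G6)}, and has $k\geqslant1$ probes, then $K$ is hyperbolic and $\vol(M)\geqslant ck$.
\end{theo}

We use the following known result. \emph{For every closed hyperbolic $3$-manifold $N$ there is a sequence of $\pi_1$-injective minimal immersions of closed, not necessarily connected, oriented surfaces into $N$ whose principal curvatures tend to zero uniformly, and whose normalized area measures on the bundle of tangent $2$-planes of $N$ converge weakly to the normalized Haar measure.} The surfaces come from the construction of~\cite{KM}. For equidistribution see~\cite{La} and~\cite{AA}, and for the curvature bound see~\cite{Se}.

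For a map $f$ of a connected surface and a loop $\gamma$, let $i(f,\gamma)$ be the least number of intersections after homotopies of both. Extend $i$ additively to disconnected surfaces and to collections of loops. The next lemma is a form of Crofton's formula.

\begin{lemm}\label{crofton}
There are absolute constants $c',C'>0$ with the following property. Let $N$ be a closed hyperbolic $3$-manifold, $\gamma$ a finite collection of closed geodesics of total length $\ell(\gamma)$, and $\kappa$ a simple closed geodesic. Then there is a map $f:F\to N$ of a closed oriented surface, with all components of genus at least two, which is transverse to $\kappa$ and satisfies
$$i(f,\gamma)\geqslant c'\frac{\ell(\gamma)\,|\chi(F)|}{\vol(N)},\qquad|f^{-1}(\kappa)|\leqslant C'\frac{\ell(\kappa)\,|\chi(F)|}{\vol(N)}.$$
\end{lemm}

\begin{proof}
Fix a small $r>0$ and take a surface far enough in the above sequence. By the Gauss--Bonnet formula its area $A$ is close to $2\pi|\chi(F)|$.

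Consider the planes at points within $r$ of $\gamma$ whose normals make an angle less than $\pi/4$ with the direction of $\gamma$, counted with multiplicity. By equidistribution the part of $F$ tangent to them has area at least a constant times $r^2\ell(\gamma)A/\vol(N)$. In $\mathbb H^3$, a lift of the surface having such a tangent plane is nearly totally geodesic. So it separates the ends of the corresponding lift of $\gamma$, and has area $O(r^2)$ in the $r$-neighborhood of that lift. Every such pair of lifts, taken modulo deck transformations, forces an intersection point that no homotopy removes. This gives the first inequality.

The part of $F$ in the $r$-tube around $\kappa$ has area $O(r^2\ell(\kappa)A/\vol(N))$. Foliate the tube by closed curves parallel to $\kappa$, and apply the area formula to the projection onto a meridian disc. One of the curves meets $F$ transversely in $O(\ell(\kappa)A/\vol(N))$ points. Compose $f$ with an isotopy of $N$ taking this curve to $\kappa$.
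\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
The knot is non-trivial by Lemma~\ref{free} and is not a satellite by Proposition~\ref{tori}. Suppose it is a torus knot. The quotient of $\pi_1(M)$ by its center is a Fuchsian lattice. The group of a ladder injects into this lattice, so it contains a hyperbolic element $g$. Choose a closed geodesic of the base orbifold having a lift that crosses the axis of $g$. The vertical singular torus over this geodesic cannot be made disjoint from a loop representing $g$. This contradicts Proposition~\ref{cross}. By Thurston's theorem~\cite{Th1}, the knot is hyperbolic.

Let $a,b$ be the meridians generating the group of a ladder. They are non-commuting parabolic elements, so after conjugation
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\\zeta&1\end{pmatrix},\qquad\zeta\ne0.$$
Discreteness gives $|\zeta|\geqslant1$ by Shimizu's lemma. The trace $2+5\zeta$ of $a^5b$ has modulus at least $3$, so the translation length of $a^5b$ exceeds $1$. This element is represented by a loop running over each edge of the ladder at most six times. We get one such loop for each probe.

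Let $N_m$ be the $m$-fold cyclic cover of $\mathbb S^3$ branched along $K$, and $\kappa\subset N_m$ the branch locus. By the hyperbolic Dehn filling theorem~\cite{Th2}, for large $m$ the manifold $N_m$ is hyperbolic and $\kappa$ is a geodesic. Moreover, $\vol(N_m)/m\to\vol(M)$, $\ell(\kappa)\to0$, and the holonomies of the quotient orbifolds converge to that of $M$. Fix $m$ so large that $\vol(N_m)\leqslant2m\vol(M)$, that $C'\ell(\kappa)\leqslant\vol(N_m)$, and that the full preimage of our $k$ loops is homotopic to a collection $\gamma$ of geodesics with $\ell(\gamma)\geqslant mk$.

Take $f:F\to N_m$ from Lemma~\ref{crofton}. Slide its intersections with $\kappa$ along $\kappa$ into the preimage of a lower arc, remove small discs around them, and project to $M$. We obtain a map of a surface $F^\circ$ with $|\chi(F^\circ)|\leqslant2|\chi(F)|$, and Proposition~\ref{cross} applies to each component. The resulting homotopies lift to $N_m$ and extend over the removed discs. Therefore
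$$\frac{c'k\,|\chi(F)|}{2\vol(M)}\leqslant i(f,\gamma)\leqslant12C|\chi(F)|,$$
and $\vol(M)\geqslant c'k/(24C)$.
\end{proof}

\section{Random knots}\label{random}
\subsection{Random knots have volume of order $n\log n$}

\begin{defi}
\emph{The random grid knot} of size $n$ is given by the diagram in which all $\theta_i,\varphi_i$ are independent and uniform. For odd $n$, \emph{the random petal knot} is given by the diagram with $\theta_i=i(n+1)/(2n)$ and independent uniform $\varphi_i$.
\end{defi}

The knot type depends only on the cyclic orders of the coordinates, so these are the models of~\cite{EHLN1,EZ}.

\begin{theo}\label{main}
There is a constant $c>0$ such that, with probability $1-O(n^{-1/200})$, the random grid knot $K$ of size $n$ is hyperbolic and
$$cn\log n\leqslant\vol(\mathbb S^3\setminus K)\leqslant3\pi n\log n.$$
The same holds for the random petal knot. The upper bound is valid for every hyperbolic knot having a rectangular diagram of size $n$.
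\end{theo}

\begin{proof}[Proof of the upper bound]
The knot group has Neuwirth's presentation, with $n$ meridional generators and $n-1$ relators, each a product of distinct generators~\cite[Section~3.5]{OSS}. Let $A$ be its Fox matrix with one column deleted. By the theorem of L\"uck and Schick and the formula for $L^2$-torsion in terms of a presentation of deficiency one~\cite[Theorems~4.3 and~4.9]{Lu}, the operator defined by $A$ on $\ell^2(\pi_1M)^{n-1}$ is injective and has Fuglede--Kadison determinant $\exp(\vol(M)/6\pi)$.

Each entry of $A$ is zero or a group element. So the spectral measure of $A^*A$, which has mass $n-1$, has first moment at most $(n-1)^2$. Jensen's inequality gives $\vol(M)/6\pi\leqslant\frac12(n-1)\log(n-1)$.
\end{proof}

For the lower bound we put the knots in good position and count probes. The obstacle to good position is the presence of short edges. We push some of them into the opposite solid torus, and stretch the gauge around the others.

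\emph{The shadow} of an edge is the shorter segment in $\mathbb T$ between its ends. The length and the projection of an edge are those of its shadow. Put $t=n^{1/200}$, and call an event \emph{typical} if it has probability $1-O(1/t)$.

Condition (G1) will always be checked in the same way. Suppose that some upper page misses $K$ and that, after a small perturbation, $\theta$ is monotonic on each upper arc. Cut along this page and sweep out the exterior by pages. The beginning of an arc adds a $1$-handle, and the end of an arc does not change the topology. So the exterior is a handlebody. The same applies to $W_-$.

\subsection{Grid knots}

\begin{prop}\label{grid}
Typically, the random grid knot can be isotoped to a good position satisfying {\rm(G6)} so that, for each scale, all but $o(n)$ of the sites at which the original diagram satisfies {\rm(P2)} become probes.
\end{prop}

\begin{proof}
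Put
$$\beta=\frac{t^{-4}}{\sqrt n},\quad\omega=\frac{t^{-3}}{\sqrt n},\quad u=\frac t{\sqrt n},\quad\delta=\frac{t^2}{\sqrt n},\quad\Delta=\frac{t^8}{\sqrt n}.$$
Write $\varphi_0,\theta_0,\varphi_1,\theta_1,\ldots$ as one cyclic sequence $(v_j)$. Edge number $j$ lies in the page $v_j$ and runs from $v_{j-1}$ to $v_{j+1}$.

\smallskip\noindent\emph{Step 1.} The following events are typical.
\begin{enumerate}
\item[(E1)] For $m\leqslant5$, the coordinates of the ends of $m$ distinct edges are never covered by $m-1$ intervals of length $100\Delta$.
\item[(E2)] At most $\sqrt t$ ends of rows shorter than $10\delta$ lie over any $\theta$-interval of length $\omega$. The same holds for columns and $\varphi$.
\item[(E3)] The shadows of a row and a column that are both shorter than $\omega$ are disjoint. If edge $j$ is shorter than $\omega$, then
\begin{equation}\label{apart}
\text{edges $j\pm2$ have length at least $10\delta$, and }|v_{j-2}-v_{j+2}|\geqslant10\delta.
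\end{equation}
\item[(E4)] Every rectangle of area at least $u^2/4$ contains the middle vertex of a path of four edges longer than $2/5$.
\item[(E5)] Edges $-1,0,1$ are longer than $10\delta$. No edge other than edge $0$, and no path of three edges, has its two ends within $\Delta$ of the two ends of edge $0$.
\end{enumerate}

Indeed, suppose $m$ edges violate (E1). The indices of their coordinates form $r\leqslant5$ runs of consecutive numbers, with at least $m+2r$ indices in all. So at least $2r+1$ independent conditions of the form $|v_i-v_j|\leqslant100\Delta$ hold. The expected number of such configurations is $O(n^r\Delta^{2r+1})=O(t^{88}/\sqrt n)=O(1/t)$.

The expected numbers of violations of (E3) and (E5) are $O(n\omega^2+n^2\omega^4+n\omega\delta)$ and $O(\Delta+n\Delta^3)$, which are $O(1/t)$. For (E2) and (E4) it suffices to consider polynomially many intervals and rectangles, of comparable size, with ends in $\frac1n\mathbb Z$. Split the indices into boundedly many classes within which the trials are independent. In (E2) the expected count is $O(1/t)$, so a given interval fails with probability $e^{-\Omega(\sqrt t)}$. In (E4) a given rectangle fails with probability $e^{-\Omega(t^2)}$.

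\smallskip\noindent\emph{Step 2. Choose the coordinates.}
Two edges form \emph{a close pair} if their ends lie in a square of side $\Delta$. By (E1), distinct close pairs are at least $10\Delta$ apart in each coordinate. The shorter edge of a close pair is \emph{selected} if its length is less than $\delta$.

Divide the $\theta$-circle into $\lceil1/\beta\rceil$ equal cells. A cell is \emph{bad} if it contains the projection of an end of a row shorter than $10\delta$, or meets the projection of a selected row. By (E2) the bad cells have total length $o(1)$. They cover less than half of any interval of length at least $10\delta$, and less than half of any interval of length at least $\omega$ that misses the projections of selected rows.

Let $x(\theta)$ have slope $1/n$ on bad cells and a constant slope, which lies in $[1,2]$, on the others. Define $y(\varphi)$ in the same way using columns. Lengths in $x,y$ will be called \emph{new}.

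\smallskip\noindent\emph{Step 3. Move the knot.}
An edge is \emph{hidden} if it is shorter than $10\delta$ and its projection is covered by bad cells. Selected edges are hidden. An edge that is not hidden has new length at least $\beta/2$. A hidden edge either is shorter than $\omega$, or its projection meets that of a selected edge of the same direction.

The shadows of a hidden row and a hidden column are disjoint. Otherwise they form a close pair. No other close pair is near it in either coordinate, so the longer of the two edges is shorter than $\omega$, contrary to (E3).

Next, every hidden edge $j$ satisfies~\eqref{apart}. Suppose a hidden row does not. Then three consecutive edges, including this row, have their coordinates in one $\theta$-interval and two $\varphi$-intervals of length $20\delta$. By (E3) the row is not shorter than $\omega$, so the $\theta$-interval meets the projection of a close pair. Add this pair to the three edges. If two edges are new, one more interval suffices. If one is new, no more are needed. If none is new, the two $\varphi$-intervals are within $\Delta$ of each other. Each case contradicts (E1). Columns are treated alike.

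Move every hidden edge through its page to its shadow, and then slightly into the opposite solid torus. Each arc is now a single edge, or consists of two edges joined by a hidden one. This gives (G1). Generic pages over cells that are not bad miss the knot, which will give (G2).

\smallskip\noindent\emph{Step 4. Choose $p$ and $q$.}
Call an arc \emph{active} if it is a single edge of new length less than $\delta/2$. An active edge forms no close pair with an edge that is not hidden. Indeed, neither edge of such a pair would be selected. So both would have length at least $\delta$, their projections would miss those of selected edges, and their new lengths would be at least $\delta/2$.

For an active row choose an end $(x_0,y_0)$ and put
$$\psi=\max\Bigl(1,\ \min\Bigl(\frac{10\Lambda u}{|x-x_0|},\ t^6-\frac{|y-y_0|}{10\Lambda u}\Bigr)\Bigr).$$
For an active column exchange $x$ and $y$, and take the reciprocal. The regions where these functions differ from $1$ have diameter $o(\Delta)$ in $\theta,\varphi$, so they are disjoint. Combine the functions into one function $\psi$, equal to $1$ elsewhere, and put $p=u/\psi$, $q=u\psi$. Then $p$ is $1/(10\Lambda)$-Lipschitz in $x$, and $q$ is $1/(10\Lambda)$-Lipschitz in $y$. So we have a gauge, and its boxes have diameter $o(\Delta)$ in $\theta,\varphi$.

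We claim that all arcs are long. Let $B(z,\Lambda)$ contain both ends of an arc $\alpha$. If $\psi(z)=1$, then $\alpha$ is active by~\eqref{apart}. But $\psi=t^{\pm6}$ at one of its ends, which is impossible in this box. So $z$ lies in the region of an active edge $e$. If $\alpha$ is another single edge, it forms a close pair with $e$. If $\alpha$ has three edges, then together with $e$ they violate (E1). If $\alpha=e$, its new length is at most $4\Lambda ut^{-6}<\beta/2$. So no case is possible, and (G4) holds vacuously.

Conditions (G3) and (G5) follow from (E4) and (E5). Conditions (G2) and (G6) hold since $p,q\geqslant ut^{-6}$ and $\Delta<n^{-2/5}$. Finally, the intervals of sites are much shorter than $\beta$, so only a fraction $o(1)$ of them meet bad cells. Over the others the isotopy merely removes some short columns from $W_+$. So (P1) holds there, and (P2) is preserved.
\end{proof}

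\subsection{Petal knots}

\begin{prop}\label{petal}
The assertion of Proposition~\ref{grid} holds for the random petal knot.
\end{prop}

\begin{proof}
Put $p=1/t$, $q=t^2/n$, $\delta=t^3/n$. All rows have length $1/2-1/(2n)$. Call a column \emph{short} if its length is less than $\delta$. The following events are typical.
\begin{enumerate}
\item[(F1)] There are at most $t^4$ short columns. If column $i$ is short, then columns $i\pm1$, $i\pm2$ are longer than $10\delta$, we have $|\varphi_{i-1}-\varphi_{i+2}|\geqslant10\delta$, and no other column shorter than $10\delta$ has an end at a height within $100\delta$ of $\varphi_i$.
\item[(F2)] If column $i$ is short and some rows lie over the interior of its projection, then one of them has both ends more than $3\Lambda p$ away from $\theta_{i-1}$.
\item[(F3)] Every $p\times(q/2)$ rectangle contains a point $(\theta_i,\varphi_i)$ such that columns $i-1$, $i$, $i+1$ are longer than $2/5$.
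\item[(F4)] Columns $-1,0,1$ are not short. No pair $\{\varphi_i,\varphi_{i+1}\}$ with $i\ne0$, and no pair $\{\varphi_{i-1},\varphi_{i+2}\}$, is within $10\delta$ of the pair $\{\varphi_0,\varphi_1\}$.
\end{enumerate}

Indeed, the expected number of short columns is $2t^3$. The other conditions in (F1) and (F4) fail with probability $O(n^2\delta^3)$. Condition (F3) is proved as (E4) was. In (F2), only $O(np)$ rows are unsuitable for a given $i$. Integrating over the length $\lambda$ of the column, we bound the probability of failure by
$$n\int_0^\delta O(np\lambda)(1-\lambda)^{n/2}\,d\lambda=O(p).$$

Let $x=\theta$, and let $y(\varphi)$ have slope $1/n$ on the projections of short columns and a constant slope elsewhere. Push each short column $i$ into $W_-$. Together with the two adjacent rows it forms a lower arc, which we call \emph{a hairpin}. Its ends lie over $\theta_{i-1}$ and $\theta_{i+1}=\theta_{i-1}+1/n$.

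If no row lies between the two rows of a hairpin, then the hairpin is an unknotted arc in a slab of $W_-$ containing no other arc. We move it to the short straight segment between its ends and push it into $W_+$. It joins columns $i-1$ and $i+1$ into one upper arc.

By (F1), all arcs are now long except the remaining hairpins. For such a hairpin take the row from (F2). It is an arc by itself by (F1), and it has no end in a box containing the ends of the hairpin. In projection to $D$ it crosses both rows of the hairpin, and it passes between them. So the closed up hairpin is a meridian of this row, and (G4) holds.

All arcs can be made monotonic, which gives (G1). Conditions (G2) and (G6) follow from (F1) and the choice of $y$, and (G3) and (G5) follow from (F3) and (F4). For each scale, (P1) fails over at most $2t^4$ intervals, and (P2) is preserved over the others.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{main}}
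Fix a site $(I,\varphi_*)$ of scale $s$. Suppose that each part $I_j$ has between $1/(20s)$ and $1/s$ columns over it, and that no two consecutive columns lie over $I$. This is always so in the petal model. In the grid model it has probability $1-o(1)$, since $1/s\to\infty$ and $n|I|^2\to0$.

Given the $\theta_i$, the ends of the columns over $I$ are then independent and uniform. Each column has the ends prescribed for a given $c_i$ with probability at least a constant times $s$. It has an end with $|w|\leqslant10$ with probability at most $40s$. Summing over the choices of the six columns, we see that (P2) holds with probability bounded below by a positive absolute constant.

There are $(1+o(1))n/100$ sites of scale $s$. Changing one coordinate of the diagram affects the sites over at most two intervals, that is, $O(n^{1/10})$ sites. By the bounded differences inequality~\cite{Mc}, the number of sites satisfying (P2) is at least a positive constant times $n$ with probability $1-e^{-\Omega(n^{4/5})}$. So, typically, this holds for all scales at once.

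The number of scales is $\log n/(20\log100)+O(1)$. By Propositions~\ref{grid} and~\ref{petal}, the knot typically has a good position satisfying (G6) with at least a constant times $n\log n$ probes. Theorem~\ref{lower} now completes the proof.\qed

\smallskip
Our argument gives the order of the volume but not its asymptotics. We expect the following, in line with the experiments in~\cite{EZ}.

\begin{conj}
In each of the two models, $\vol(\mathbb S^3\setminus K)/(n\log n)$ converges in probability to a constant.
\end{conj}

\end{document}
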